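\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\om{\omega}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Boundary Harnack principle and Widder theorem for the PME]{The near field of the porous medium equation: a boundary Harnack principle and a Widder theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cort\'azar, Quir\'os and Wolanski showed that on the half-line, close to the boundary, nonnegative solutions to the porous medium equation behave for large times like a multiple of $x^{1/m}$. We prove a local principle that lies behind this result. Let $h$ be the positive harmonic function of an unbounded non-tangentially accessible domain in $\R^N$. For every bounded solution to $u_t=\Delta(|u|^{m-1}u)$, $m>1$, that vanishes on a portion of the boundary, the quotient $|u|^{m-1}u/h$ satisfies a scale invariant H\"older estimate up to the boundary, provided that $h$ vanishes uniformly to an order less than $2m/(m-1)$. This condition is also necessary. No sign or nondegeneracy assumption is made on $u$. Under the same condition we obtain an intrinsic Harnack inequality for the quotient, and we classify all nonnegative solutions to the Dirichlet problem: they correspond one-to-one to the measures on the closed domain that satisfy an optimal growth condition. The dipoles are the solutions that correspond to point masses on the boundary.
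\end{abstract}

\maketitle

\section{Introduction}
\label{sect-intro}

We study the porous medium equation (PME) with zero boundary values,
\begin{equation}
\label{eq:main}
u_t=\Delta u^m\quad\text{in }\Om,\qquad u=0\quad\text{on }\partial\Om,
\end{equation}
where $m>1$ and $\Om\subset\R^N$. Powers are signed, $u^m=|u|^{m-1}u$, and the same convention applies to the power $1/m$.

On the half-line, Kamin and V\'azquez~\cite{KV} identified the large time limit of compactly supported solutions with nonzero first moment, which is a dipole. Cort\'azar, Quir\'os and Wolanski~\cite{CQW} completed the picture in the near field: for nonnegative data, $t^{(2m+1)/(2m)}u^m(x,t)$ converges on bounded sets to a multiple of the harmonic function $x$. Their barriers are built from the explicit formula for the dipole. Harmonic functions also describe the near field in exterior domains~\cite{BQV}, and dipoles exist in half-spaces~\cite{HV}. These results lead to two general questions. Does $u^m$ always behave near the boundary like a multiple of a harmonic function? And what are all the nonnegative solutions to~\eqref{eq:main}?

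The first question asks for a boundary Harnack principle. Avelin, Gianazza and Salsa~\cite{AGS} proved Carleson estimates for degenerate equations in Lipschitz cylinders. They also pointed out that the principle cannot hold in its usual form, because a positive solution may vanish at the boundary arbitrarily fast. In smooth bounded domains, a nontrivial nonnegative solution has $u^m$ comparable to the distance to the boundary after a waiting time~\cite{AP,BV}. From that time on, Jin, Ros-Oton and Xiong~\cite{JRX} proved that the quotient is H\"older continuous, which is the starting point of their optimal regularity theory. Their estimate depends on a positive lower bound for the quotient. It therefore leaves out sign changes, the waiting period, and the points where the free boundary meets $\partial\Om$. Related results are available for the $p$-Laplacian in $C^{1,1}$ cylinders~\cite{AKN} and for fractional equations~\cite{HJX}.

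The second question asks for a Widder theorem. In the whole space it was answered by Aronson and Caffarelli~\cite{AC}, B\'enilan, Crandall and Pierre~\cite{BCP}, and Dahlberg and Kenig~\cite{DK1}; see~\cite{GMPS} for weighted equations. Smooth bounded domains were treated in~\cite{DK2}. We are not aware of a corresponding theorem even for a half-space.

Our aim is to answer both questions under one sharp geometric condition. Throughout, $\Om$ is non-tangentially accessible (NTA) in the sense of~\cite{JK} at all scales, and $0\in\partial\Om$. Lipschitz epigraphs and Lipschitz cones are examples, and the proofs also cover the half-line. Such a domain carries a positive harmonic function $h$ vanishing on $\partial\Om$, unique up to a factor; see~\cite{GS}. For $x\in\overline\Om$ we write
\[
\Om(x,r)=\Om\cap B(x,r),\quad H(x,r)=\sup_{\Om(x,r)}h,\quad \theta=\frac{m-1}m,\quad \tau(x,r)=\frac{r^2}{H(x,r)^{\theta}}.
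\]
The object of our study is the quotient
\[
\om=u^m/h.
\]
We say that $\Om$ is \emph{wide} if there are $c_0>0$ and $0<d<2m/(m-1)$ such that
\begin{equation}
\label{eq:wide}
H(x,\varrho)\ge c_0(\varrho/r)^dH(x,r),\qquad x\in\overline\Om,\quad 0<\varrho<r.
\end{equation}
Equivalently, with $\sigma=2-d\theta>0$,
\begin{equation}
\label{eq:tau}
\tau(x,\varrho)\le C(\varrho/r)^\sigma\tau(x,r),\qquad x\in\overline\Om,\quad 0<\varrho<r.
\end{equation}
Unless otherwise indicated, constants depend only on $N$, $m$, $d$, $c_0$ and the NTA constants. Our main result is the following.

\begin{teo}
\label{teo:BHP}
Let $\Om$ be wide. There are $C>0$ and $\nu\in(0,1)$ with the following property. Let $x_0\in\overline\Om$, $r,S>0$ and $T=r^2S^{-\theta}$. Let $u$ be a solution in $\Om(x_0,2r)\times(t_0-2T,t_0]$ that vanishes on $\partial\Om$ and satisfies $|u|^m\le S$. Then
\begin{align}
\label{eq:bound}
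|\om(x,t)|&\le \frac{CS}{H(x_0,r)},\\
\label{eq:holder}
|\om(x,t)-\om(y,s)|&\le\frac{CS}{H(x_0,r)}\Big(\frac{|x-y|}r+\frac{|t-s|}T\Big)^\nu
\end{align}
for all $(x,t),(y,s)\in\Om(x_0,r)\times(t_0-T,t_0]$.

Conversely, if~\eqref{eq:bound} holds with a uniform constant for all such cylinders and all nonnegative solutions, then $\Om$ is wide.
\end{teo}

Thus, in a wide domain $\om$ extends continuously to $\partial\Om$, where it may be positive, negative or zero. For nonnegative solutions it satisfies a Harnack inequality that makes no distinction between interior and boundary points.

\begin{teo}
\label{teo:harnack}
Let $\Om$ be wide. There are $c,C,\Lambda>0$ with the following property. Let $x_0\in\overline\Om$, $r,k>0$, $T=\tau(x_0,r)k^{-\theta}$ and $t\ge t_0+CT$. If $u\ge0$ is a solution in $\Om(x_0,2\Lambda r)\times[t_0-T,t]$ that vanishes on $\partial\Om$, and $\om(x_0,t_0)\ge k$, then
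\[
\om(\cdot,t)\ge c\,k\Big(\frac{T}{t-t_0}\Big)^{1/\theta}\quad\text{in }\Om(x_0,r).
\]
\end{teo}

We turn to the second question. Put $B_R=B(0,R)$ and $V(R)=R^{N+\frac2{m-1}}H(0,R)$. For a nonnegative Radon measure $\lambda$ on $\overline\Om$, let
\[
\|\lambda\|_r=\sup_{R\ge r}\frac{\lambda(B_R)}{V(R)},\qquad \ell(\lambda)=\lim_{r\to\infty}\|\lambda\|_r.
\]
We call $\lambda$ the \emph{trace} of $u$ if
\[
\lim_{t\to0^+}\int_\Om u(x,t)h(x)\psi(x)\,dx=\int_{\overline\Om}\psi\,d\lambda\quad\text{for all }\psi\in C_c(\overline\Om).
\]
The trace is allowed to charge the boundary.

\begin{teo}
\label{teo:widder}
Let $\Om$ be wide.
\begin{enumerate}
\item[(i)] Every nonnegative solution to~\eqref{eq:main} in $\Om\times(0,T)$ has a trace $\lambda$, and $\ell(\lambda)\le CT^{-1/(m-1)}$.
\item[(ii)] Two nonnegative solutions in $\Om\times(0,T)$ with the same trace coincide.
\item[(iii)] Every $\lambda$ with $\ell(\lambda)<\infty$ is the trace of a nonnegative solution defined for $0<t<c\,\ell(\lambda)^{1-m}$, and for all $t>0$ if $\ell(\lambda)=0$.
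\end{enumerate}
\end{teo}

No growth at infinity is assumed in (i) or (ii). The near field limit now follows by scaling. If $\Om$ is a cone with vertex $0$, then $h$ is homogeneous of some degree $d_0$. We set
\[
\beta=\frac1{(N+d_0)(m-1)+2},\qquad\alpha=(N+d_0)\beta,
\]
and denote by $D_M$ the solution with trace $M\delta_0$, the dipole of the cone.

\begin{coro}
\label{cor:near}
Let $\Om$ be a wide cone, and let $u\ge0$ be the solution whose trace has total mass $M\in(0,\infty)$. Then, for every $K>0$,
\[
\lim_{t\to\infty}t^{m\alpha+d_0\beta}\sup_{x\in\Om(0,Kt^\beta)}\frac{|u^m(x,t)-D_M^m(x,t)|}{h(x)}=0.
\]
In the near field, $|x|=o(t^\beta)$, the function $t^{m\alpha+d_0\beta}u^m/h$ converges uniformly to $c_*M^{\beta(2m-(m-1)d_0)}$, where $c_*>0$ does not depend on $u$.
\end{coro}

\noindent\emph{Remarks. } (a) Suppose that $x+\Gamma\subset\Om$ for all $x\in\overline\Om$, where $\Gamma$ is a circular cone whose harmonic function has degree $d$. Comparison with that function gives~\eqref{eq:wide}. Since $2m/(m-1)>2$ and $x_N^2-|x'|^2/(N-1)$ is harmonic, epigraphs with Lipschitz constant at most $(N-1)^{-1/2}$ are wide for every $m$. A cone with smooth cross section is wide if and only if $d_0<2m/(m-1)$. For a planar sector this means an opening larger than $\pi(m-1)/(2m)$.

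\noindent (b) Theorems~\ref{teo:BHP} and~\ref{teo:harnack} are local, so by (a) they apply near the boundary of any $C^1$ domain. On a smooth boundary, Theorem~\ref{teo:BHP} shows that the normal derivative of $u^m$ exists everywhere and is H\"older continuous in space and time. By the Arzel\`a--Ascoli theorem, it also turns any far field limit obtained by scaling in a wide cone into a near field limit, whatever the sign of the solution.

\noindent (c) Theorem~\ref{teo:widder} fails in every cone with $d_0\ge2m/(m-1)$. There the stationary solution $h^{1/m}$ is global, but its trace has $\ell(\lambda)>0$. We do not classify the solutions in such cones, nor do we determine the best exponent $\nu$.

\medskip

The proof of Theorem~\ref{teo:BHP} needs no De Giorgi iteration at the boundary. Its main step, Lemma~\ref{lem:hopf}, carries a strict inequality between $u^m$ and a multiple $\mu h$ from an interior ball to the boundary, uniformly in $\mu\in\R$. To do so we replace $u$ by its minimum over future times and integrate in time, which leaves a linear elliptic inequality. Section~\ref{sect-above} contains the upper bound and the necessity of~\eqref{eq:wide}, and Section~\ref{sect-below} the lower bounds. They are combined in Section~\ref{sect-osc}. Section~\ref{sect-traces} deals with Theorem~\ref{teo:widder} and its corollary.

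\section{Control from above}
\label{sect-above}

In this section we prove~\eqref{eq:bound} and its converse. We first fix the terminology and list the standard facts that will be used.

A solution (subsolution, supersolution) is a continuous function $u$ with $\nabla u^m\in L^2_{\rm loc}$ that satisfies $u_t=\Delta u^m$ ($\le$, $\ge$) in the sense of distributions. Boundary values are taken continuously. Bounded solutions have an interior modulus of continuity that depends only on their bound~\cite{DiB1}. The minimum of two supersolutions is a supersolution, and a subsolution $u$ and a supersolution $v$ satisfy Kato's inequality $\partial_t(u-v)_+\le\Delta(u^m-v^m)_+$; see~\cite{Otto,Vazquez-book}.

Let $G_D$ be the Green operator of a bounded open set $D$. If $u,v$ as above are continuous in $\overline D\times[t_1,t_2]$ and $u\le v$ on $\partial D\times[t_1,t_2]$, integration of Kato's inequality in time and the elliptic maximum principle give
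\begin{equation}
\label{eq:comparison}
\int_{t_1}^{t_2}(u^m-v^m)_+\,dt\le G_D\big[(u-v)_+(\cdot,t_1)\big].
\end{equation}
This contains the comparison principle.

The sets $\Om(x,r)$ are regular for the Dirichlet problem. The Harnack, Carleson and boundary Harnack inequalities for harmonic functions in NTA domains~\cite{JK} provide $\kappa\in(0,1/8)$ and $\Lambda\ge4$ such that the following holds for all $x\in\overline\Om$ and $r>0$.
\begin{enumerate}
\item[(E1)] $H(x,2r)\le CH(x,r)$, and $\Om(x,r)$ contains a ball of radius $8\kappa r$.
\item[(E2)] If $v$ is harmonic in $\Om(x,2r)$, vanishes on $\partial\Om\cap B(x,2r)$, and $|v|\le1$, then $|v|\le Ch/H(x,r)$ in $\Om(x,r)$.
\item[(E3)] If $B(z,2\rho r)\subset\Om(x,r)$, then $h\ge c_\rho H(x,r)$ in $B(z,\rho r)$. Moreover, $g=G_{\Om(x,\Lambda r)}[\mathbf 1_{B(z,\rho r)}]$ satisfies $g\ge c_\rho r^2h/H(x,r)$ in $\Om(x,2r)$, and $g\le C_\rho r^2h/H(x,r)$ in $\Om(x,\Lambda r)$.
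\end{enumerate}

Given $x_0$, $r$ and $k>0$, we may measure lengths in units of $r$, $h$ in units of $H(x_0,r)$, $\om$ in units of $k$, and time in units of $\tau(x_0,r)k^{-\theta}$. This \emph{normalization} preserves the equation and all the constants. From now on $\Om$ is wide, except in Proposition~\ref{prop:converse}.

We start with a linear estimate, proved by successive harmonic replacements as in~\cite{Wang}.

\begin{lema}
\label{lem:linear}
Let $x\in\Om$, $r_k=2^{-k}r$, $\Om_k=\Om(x,r_k)$ and $H_k=H(x,r_k)$. If $v\in C(\overline{\Om_0})$ vanishes on $\partial\Om\cap B(x,r)$ and has bounded Laplacian, then
\[
\frac{\sup_{\Om_j}|v|}{H_j}\le C\,\frac{\sup_{\Om_0}|v|}{H_0}+C\sum_{k=0}^j\frac{r_k^2\sup_{\Om_k}|\Delta v|}{H_k},\qquad j\ge0.
\]
\end{lema}
\begin{proof}
Let $v_k$ be the harmonic function in $\Om_k$ with the boundary values of $v$, and let $e_k=r_k^2\sup_{\Om_k}|\Delta v|$. Then $|v-v_k|\le e_k$ in $\Om_k$. Hence $v_{k+1}-v_k$ is harmonic in $\Om_{k+1}$, vanishes on $\partial\Om\cap B(x,r_{k+1})$, and is bounded by $e_k$. By (E1) and (E2), it is bounded by $Ce_kH_j/H_k$ in $\Om_j$ for $j>k$. The same argument applies to $v_0$. Now write $v=v_0+\sum_{k<j}(v_{k+1}-v_k)+(v-v_j)$.
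\end{proof}

As $j\to\infty$, the left-hand side tends to $|v(x)|/h(x)$. If $-\Delta v=h^{1/m}$, the terms of the sum are exactly $\tau(x,r_k)$. Therefore~\eqref{eq:tau} and (E1) yield
\begin{equation}
\label{eq:green}
G_{\Om(x_0,\Lambda r)}[h^{1/m}]\le C\tau(x_0,r)\,h\quad\text{in }\Om(x_0,2r).
\end{equation}

The upper bound comes from a barrier in separate variables.

\begin{prop}
\label{prop:above}
Under the hypotheses of Theorem~\ref{teo:BHP}, estimate~\eqref{eq:bound} holds in $\Om(x_0,5r/4)\times(t_0-3T/2,t_0]$.
\end{prop}
\begin{proof}
We normalize so that $r=S=H(x_0,1)=1$ and $t_0=0$. Let $D=\Om(x_0,7/4)$. Let $\Psi_0$ be harmonic in $D$, with continuous boundary values in $[0,2^{1/\theta}]$ that vanish in $B(x_0,3/2)$ and equal $2^{1/\theta}$ on $\partial B(x_0,7/4)$. Every component of $D$ reaches this sphere, so $\Psi_0>0$ in $D$. The iterates
\[
\Psi_{n+1}=\Psi_0+\tfrac1{m-1}G_D[\Psi_n^{1/m}]
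\]
increase, and they are uniformly bounded because $m>1$. Their limit $\Psi\in C(\overline D)$ has the boundary values of $\Psi_0$ and satisfies
\begin{equation}
\label{eq:Psi}
-\Delta\Psi=\tfrac1{m-1}\Psi^{1/m},\qquad0<\Psi\le C\quad\text{in }D.
\end{equation}
Hence $U=(t+2)^{-1/(m-1)}\Psi^{1/m}$ is a solution, and $\pm u\le U$ on $\partial D\times(-2,0]$. Since $U\to\infty$ in $D$ as $t\to-2$, letting $t_1\to-2$ in~\eqref{eq:comparison} gives $|u|\le U$.

It remains to show that $\Psi(x)\le Ch(x)$ for $x\in\Om(x_0,5/4)$. We apply Lemma~\ref{lem:linear} with radius $1/4$. The numbers $b_j=\sup_{\Om_j}\Psi/H_j$ satisfy
\[
b_j\le C+C\sum_{k=0}^j\tau(x,r_k)\,b_k^{1/m}\le C+C\max_{k\le j}b_k^{1/m}.
\]
Since $m>1$, they are uniformly bounded, and we let $j\to\infty$.
\end{proof}

The same barrier shows that the geometric condition cannot be relaxed.

\begin{prop}
\label{prop:converse}
If~\eqref{eq:bound} holds with a uniform constant for nonnegative solutions, then $\Om$ is wide.
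\end{prop}
\begin{proof}
Let $x_0\in\Om$ and $r>0$, and normalize as before. The construction of $\Psi$ did not use~\eqref{eq:wide}. The hypothesis, applied to $U$, gives $\Psi(x_0)\le Ch(x_0)$.

Put $r_k=\Lambda^{-k}$ and $\tau_k=\tau(x_0,r_k)$. Take a ball $B(z,8\kappa r_1)\subset\Om(x_0,r_1)$, and let $a>0$ be the infimum of $\Psi$ in $B(z,\kappa r_1)$. By~\eqref{eq:Psi} and (E3), $\Psi\ge ca^{1/m}h$ in $\Om(x_0,2r_1)$. In particular $a\ge ca^{1/m}$, so that $a\ge c$ and $\Psi\ge ch$ in $\Om(x_0,2r_1)$.

For $k\ge1$ let $v_k$ be the harmonic replacement of $\Psi$ in $\Om(x_0,r_k)$, so that $0\le v_k\le\Psi$. By (E3) at radius $r_{k+1}$,
\[
\Psi-v_k\ge c\,G_{\Om(x_0,r_k)}[h^{1/m}]\ge c\,\tau_{k+1}h\quad\text{in }\Om(x_0,2r_{k+1}).
\]
The maximum principle gives $v_{k+1}-v_k\ge c\tau_{k+1}h$ in $\Om(x_0,r_{k+1})$. Adding these inequalities at $x_0$, and using (E1) for $\tau_1$, we get $\sum_{k\ge0}\tau_k\le C\tau_0$.

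This holds for every initial radius. Hence the tails $\Sigma_j=\sum_{k\ge j}\tau_k$ satisfy $\Sigma_j\le C(\Sigma_j-\Sigma_{j+1})$, and they decay geometrically. Together with (E1), this proves~\eqref{eq:tau} for some $\sigma>0$, first in $\Om$ and then by continuity in $\overline\Om$.
\end{proof}

\section{Control from below}
\label{sect-below}

We now compare a supersolution with the stationary solutions $(\mu h)^{1/m}$. The next lemma covers at once the degenerate case $\mu=0$, the nearly linear case $\delta\ll|\mu|$, and sign changes.

\begin{lema}
\label{lem:hopf}
Let $B(z,2\rho r)\subset\Om(x_0,r)$, $\mu\in\R$ and $\delta>0$. Let $u$ be a supersolution in $\Om(x_0,\Lambda r)\times[0,T]$ with $\om\ge\mu$ there, and with $\om\ge\mu+\delta$ in $B(z,\rho r)\times[0,T]$. If $T\ge C_\rho\tau(x_0,r)(|\mu|+\delta)^{-\theta}$, then
\[
\om(\cdot,T)\ge\mu+c_\rho\delta\quad\text{in }\Om(x_0,2r).
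\]
\end{lema}
\begin{proof}
We may assume that $r=H(x_0,1)=1$. Let $D=\Om(x_0,\Lambda)$ and
\[
\underline u(x,t)=\min\Big\{\big((\mu+\delta)h(x)\big)^{1/m},\ \min_{t\le s\le T}u(x,s)\Big\}.
\]
We claim that $\underline u_t\ge\Delta\underline u^m$ in distributions. Restrict the inner minimum to the times $s=t+iT/n\le T$, $i=0,1,\dots$. Between consecutive multiples of $T/n$, the resulting function is a minimum of finitely many supersolutions. At those multiples one term is dropped, so the function jumps upwards. Thus it satisfies the inequality. It converges locally uniformly to $\underline u$ as $n\to\infty$, which proves the claim.

The function $W=\int_0^T(\underline u^m-\mu h)\,dt$ satisfies
\[
0\le W\le T\big(u^m(\cdot,T)-\mu h\big)\quad\text{in }D,\qquad W=T\delta h\quad\text{in }B(z,\rho),
\]
and
\[
\Delta W\le\underline u(\cdot,T)-\underline u(\cdot,0)\le\big((\mu+\delta)^{1/m}-\mu^{1/m}\big)h^{1/m}\le E\,h^{1/m},
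\]
where $E=C\delta(|\mu|+\delta)^{-\theta}$. Hence $W+E\,G_D[h^{1/m}]$ is nonnegative and superharmonic in $D$, and it is at least $c_\rho T\delta$ in $B(z,\rho)$. By the minimum principle it is at least $c_\rho T\delta g$ in $D$, with $g$ as in (E3). Using (E3) and~\eqref{eq:green}, we arrive at
\[
T\big(\om(\cdot,T)-\mu\big)\ge W/h\ge c_\rho T\delta-CE\quad\text{in }\Om(x_0,2).
\]
The condition on $T$ makes the last term at most half of the previous one.
\end{proof}

Next we show that a gap, once created, persists.

\begin{lema}
\label{lem:persist}
Let $D\subset\Om$ be bounded and open. Let $\psi\in C(\overline D)\cap H^1_{\rm loc}(D)$ satisfy $0\le\psi\le h$ and $-\Delta\psi\le K\psi$ in $D$, and $\psi=0$ on $\partial D$. Let $u$ be a supersolution, continuous in $\overline D\times[t_1,t_2]$, with $\om\ge\mu$ and $u^m(\cdot,t_1)\ge\mu h+\delta\psi$. If $(|\mu|+\delta)h\le S$ in $D$, then
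\[
u^m\ge\mu h+\delta e^{-mKS^\theta(t-t_1)}\psi\quad\text{in }D\times[t_1,t_2].
\]
\end{lema}
\begin{proof}
Call $F$ the right-hand side. It is nonincreasing in time, and $|F|\le S$. The difference quotients of $s\mapsto s^{1/m}$ on $[-S,S]$ are at least $S^{-\theta}/m$. Hence $(F^{1/m})_t\le S^{-\theta}F_t/m\le\Delta F$, and comparison gives the result.
\end{proof}

For nonnegative solutions, positivity at a single time is enough. We use the logarithmic time scale, as in~\cite{AP,DGV}.

\begin{prop}
\label{prop:expansion}
Let $B(z,2\rho r)\subset\Om(x_0,r)$. Let $u\ge0$ be a supersolution in $\Om(x_0,\Lambda r)\times[t_1,t]$ with $\om(\cdot,t_1)\ge k>0$ in $B(z,\rho r)$. If $t-t_1\ge C_\rho\tau(x_0,r)k^{-\theta}$, then
\[
\om(\cdot,t)\ge c_\rho\Big(\frac{\tau(x_0,r)}{t-t_1}\Big)^{1/\theta}\quad\text{in }\Om(x_0,2r).
\]
\end{prop}
\begin{proof}
We normalize so that $r=k=H(x_0,1)=1$ and $t_1=0$. Let $\phi$ be the first Dirichlet eigenfunction of $B(z,\rho)$, with maximum $1$. If $\eta=\eta(\rho)$ is small, then $\eta\phi\le h$ and $(1+t)^{-1/(m-1)}(\eta\phi)^{1/m}$ is a subsolution in that ball, so it stays below $u$.

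The function $w(x,s)=e^{s/(m-1)}u(x,e^s-1)$ satisfies $w_s\ge\Delta w^m+w/(m-1)$, and hence it is a supersolution. We have just shown that $w^m\ge c_\rho h$ in $B(z,\rho/2)$ for $0\le s\le\log(1+t)$. If $t\ge C_\rho$, Lemma~\ref{lem:hopf} with $\mu=0$ gives $w^m\ge c_\rho h$ in $\Om(x_0,2)$ at $s=\log(1+t)$. This means that $\om(\cdot,t)\ge c_\rho(1+t)^{-1/\theta}$ there.
\end{proof}

\section{Control of the oscillation}
\label{sect-osc}

The purpose of this section is to prove Theorems~\ref{teo:BHP} and~\ref{teo:harnack}. We first show that the values of $\om$ at one interior point decide which of its two bounds can be improved.

\begin{lema}
\label{lem:osc}
There are $T_*>2$ and $\eta_0\in(0,1/4)$ with the following property. Let $H(x_0,1)=1$, and let $u$ be a solution in $\Om(x_0,\Lambda^2)\times[-T_*,0]$ with $\mu_-\le\om\le\mu_+$, where $\max|\mu_\pm|=1$ and $\delta=\mu_+-\mu_->0$. Then one of the inequalities
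\[
\om\ge\mu_-+\eta_0\delta,\qquad\om\le\mu_+-\eta_0\delta
\]
holds throughout $\Om(x_0,1)\times[-2,0]$.
\end{lema}
\begin{proof}
Replacing $u$ by $-u$ if necessary, we assume that $\mu_+=1$. Take a ball $B(z,8\kappa)\subset\Om(x_0,1)$, so that $c\le h\le1$ in $B(z,4\kappa)$. There is $\rho\in(0,\kappa)$, independent of $T_*$ and $\delta$, such that
\begin{equation}
\label{eq:interior}
|\om(x,t)-\om(z,t)|\le\delta/4,\qquad x\in B(z,2\rho),\quad 1-T_*\le t\le0.
\end{equation}
For $\delta\ge1/2$ this follows from the interior modulus of continuity. For $\delta<1/2$, $u$ lies between two positive constants in $B(z,4\kappa)$, and so it is smooth there. Then $v=u^m-h$ solves the uniformly parabolic equation $v_t=mu^{m-1}\Delta v$, with $|v|\le\delta$, and~\eqref{eq:interior} follows from~\cite{KS}.

We will use Lemma~\ref{lem:hopf} with $r=\Lambda$ and the ball $B(z,\rho)$. Let $T_1$ be a time that is admissible in that lemma whenever the absolute value of the level and the gap add up to at least $1/4$. We set $T_*=2T_1+3$ and $I=[-2T_1-2,-T_1-2]$.

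Suppose first that $\om(z,t)\ge\mu_-+\delta/2$ for all $t\in I$. Then $\om\ge\mu_-+\delta/4$ in $B(z,\rho)\times I$. Since $|\mu_-|+\delta/4\ge1/4$, Lemma~\ref{lem:hopf} gives $\om\ge\mu_-+c\delta$ in $\Om(x_0,\Lambda)$ at time $-T_1-2$. Now apply Lemma~\ref{lem:persist} in $D=\Om(x_0,\Lambda)$, where $\psi$ is a small multiple of the function $g$ of (E3) with $r=1$. Note that $-\Delta g=\mathbf 1_{B(z,\rho)}\le Cg$. We obtain the first alternative.

Otherwise, by~\eqref{eq:interior}, there is $t_1\in I$ such that $-\om(\cdot,t_1)\ge-1+\delta/4$ in $B(z,2\rho)$. We apply Lemma~\ref{lem:persist} to $-u$ in this ball, with $\psi$ a small multiple of its first eigenfunction. It gives $-\om\ge-1+c\delta$ in $B(z,\rho)\times[t_1,0]$. The level is now $-1$, so $T_1$ is admissible in Lemma~\ref{lem:hopf} however small $c$ is. Using that lemma on $[t-T_1,t]$ for each $t\in[-2,0]$, we obtain the second alternative.
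\end{proof}

Iteration yields a power decay of the oscillation.

\begin{prop}
\label{prop:osc}
There is $\nu\in(0,1)$ with the following property. Let $x_0\in\overline\Om$, $M>0$ and $T=\tau(x_0,r)M^{-\theta}$. If $u$ is a solution in $\Om(x_0,r)\times(t_0-T,t_0]$ with $|\om|\le M$, then
\[
\osc_{\Om(x_0,sr)\times(t_0-s^2T,t_0]}\om\le CMs^{2\nu},\qquad0<s\le1.
\]
\end{prop}
\begin{proof}
By~\eqref{eq:tau} we can fix $\eta\le\Lambda^{-2}$ so that the radii $r_k=\eta^kr$ satisfy $T_*\tau(x_0,r_{k+1})<\tau(x_0,r_k)$. We construct nested intervals $[\mu_-^k,\mu_+^k]$ of length $2M(1-\eta_0)^k$ that contain the values of $\om$ in
\[
Q_k=\Om(x_0,r_k)\times\big(t_0-\tau(x_0,r_k)M_k^{-\theta},t_0\big],\qquad M_k=\max|\mu_\pm^k|.
\]
We start with $[-M,M]$. Given the $k$-th interval, Lemma~\ref{lem:osc}, normalized at radius $r_{k+1}$ and amplitude $M_k$, provides the next one. The new bounds hold during a time $2\tau(x_0,r_{k+1})M_k^{-\theta}$. This covers $Q_{k+1}$, because $M_{k+1}\ge(1-2\eta_0)M_k\ge M_k/2$. Finally, $M_k\le M$ and $\tau(x_0,r_k)\ge\eta^{2k}\tau(x_0,r)$, so $Q_k$ contains the cylinder of the statement for $s\le\eta^k$.
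\end{proof}

Letting $r\to\infty$ and then $s\to0$, we also get a Liouville theorem: a solution in $\Om\times(-\infty,0]$ with $|u|^m\le Mh$ is of the form $(\mu h)^{1/m}$.

\begin{proof}[Proof of Theorem~\ref{teo:BHP}]
In view of Propositions~\ref{prop:above} and~\ref{prop:converse}, only~\eqref{eq:holder} remains. Assume that $s\le t$, and apply Proposition~\ref{prop:osc} with vertex $(x,t)$, radius $r/4$ and $M=CS/H(x_0,r)$. If $C$ is large, its cylinder lies inside the one in Proposition~\ref{prop:above}. This gives~\eqref{eq:holder} when $(y,s)$ belongs to that cylinder. Otherwise~\eqref{eq:holder} follows from~\eqref{eq:bound}.
\end{proof}

For the Harnack inequality we use the point selection argument of~\cite{KS,DiB2}.

\begin{proof}[Proof of Theorem~\ref{teo:harnack}]
We normalize so that $r=k=H(x_0,1)=1$ and $t_0=0$. By Proposition~\ref{prop:expansion} with $\rho=\kappa$, there is a constant $b\ge1/\theta$ for which the following holds.
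\begin{enumerate}
\item[($*$)] If $\om\ge k'$ in $\Om(y,\varrho)$ at some time, then $\om\ge2^{-b}k'$ in $\Om(y,2\varrho)$ after a time $C\tau(y,\varrho)(k')^{-\theta}$.
\end{enumerate}

By Theorem~\ref{teo:BHP}, the function $(1-|x-x_0|-2|s|)_+^b\,\om(x,s)$ attains its maximum over $x\in\overline\Om$, $s\le0$, at some point $(x_1,t_1)$. Write $2a=1-|x_1-x_0|-2|t_1|$ and $K=\om(x_1,t_1)$. Then
\[
K\ge(2a)^{-b},\qquad\om\le2^bK\quad\text{in }\Om(x_1,a/2)\times[t_1-a/4,t_1].
\]
Since $(2^bK)^{-\theta}\le a^{b\theta}\le a$, \eqref{eq:tau} shows that $\tau(x_1,ca)(2^bK)^{-\theta}\le a/4$ if $c$ is small. Hence Proposition~\ref{prop:osc} applies with radius $ca$, and gives $\om(\cdot,t_1)\ge K/2$ in $\Om(x_1,c'a)$. If $n$ is the first integer with $2^{-n}\le c'a$, we have
\[
\om(\cdot,t_1)\ge c''2^{nb}\quad\text{in }\Om(x_1,2^{-n}).
\]
We apply ($*$) $n$ times, and find that $\om(\cdot,t_2)\ge c''$ in $\Om(x_1,1)$ at a time $t_2$ with
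\[
-\tfrac12\le t_2\le C(c'')^{-\theta}\sum_{j\ge1}\tau(x_1,2^{-j})\le C.
\]
If $t$ is larger than a suitable constant, a last application of Proposition~\ref{prop:expansion} gives $\om(\cdot,t)\ge ct^{-1/\theta}$ in $\Om(x_1,2)\supset\Om(x_0,1)$.
\end{proof}

\section{Initial traces and the near field limit}
\label{sect-traces}

In this section all solutions are nonnegative, are defined in the whole of $\Om$, and vanish on $\partial\Om$. We identify $hu(t)$ with the measure $h(x)u(x,t)\,dx$.

The natural test functions $h\psi$ are inconvenient, because their Laplacian is not controlled by $h$. We smooth them with the Dirichlet heat semigroup $P_s$ of $\Om$. If $W\in C(\overline\Om)$ vanishes on $\partial\Om$, $\Delta W$ is continuous, and both grow at most polynomially, then Dynkin's formula gives
\begin{equation}
\label{eq:dynkin}
P_sW-W=\int_0^sP_\xi\Delta W\,d\xi.
\end{equation}
In particular $P_sh=h$. By the theorem of Gyrya and Saloff-Coste~\cite{GS}, the kernel of $P_s$ is $h(x)h(y)q_s(x,y)$, where $q_s$ is symmetric and continuous in $\overline\Om\times\overline\Om$, and
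\begin{equation}
\label{eq:gauss}
0\le q_s(x,y)\le Cs^{-N/2}H(x,\sqrt s)^{-2}e^{-c|x-y|^2/s}.
\end{equation}
Define $Q_s\psi=P_s(h\psi)/h$ and $A_s\psi=s^{-1}\int_0^sQ_\xi\psi\,d\xi$. These operators are positive and preserve constants. By~\eqref{eq:gauss} and (E1), their kernels give mass at most $Ce^{-c\varrho^2/s}$ to $\{|y-x|>\varrho\}$. Thus, for $\psi\in C_c(\overline\Om)$, the functions $Q_s\psi$ and $A_s\psi$ are continuous in $\overline\Om$ with Gaussian decay, and $A_s\psi\to\psi$ uniformly as $s\to0$.

If $u$ grows at most polynomially for $t_1\le t\le t_2$, we take $W=\int_{t_1}^{t_2}u^m\,dt$ in~\eqref{eq:dynkin} and integrate against $h\psi$. The result is
\begin{equation}
\label{eq:identity}
\int_\Om\big(u(t_2)-u(t_1)\big)h\,A_s\psi\,dx=\frac1s\int_{t_1}^{t_2}\!\!\int_\Om u^mh\,(Q_s\psi-\psi)\,dx\,dt.
\end{equation}

Our first step is a smoothing effect, which makes the right-hand side integrable down to $t=0$. Let $\gamma=2/((N+d)(m-1)+2)\in(0,1)$.

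\begin{lema}
\label{lem:smoothing}
Let $u$ be a solution such that
\begin{equation}
\label{eq:K}
\|hu(t)\|_r\le K,\qquad0<t<T,
\end{equation}
and put $\vartheta=\min\{t,T-t,K^{1-m}\}$. Then, for $R\ge r$,
\begin{gather}
\label{eq:smoothing}
u^{m-1}(\cdot,t)\le CR^2K^{(m-1)\gamma}\vartheta^{\gamma-1}\quad\text{in }\Om(0,R),\\
\label{eq:moment}
\int_{\Om(0,R)}u^m(t)h\,dx\le CK^{1+(m-1)\gamma}\vartheta^{\gamma-1}R^2V(R).
\end{gather}
\end{lema}
\begin{proof}
Let $x\in\Om(0,R)$ with $k=\om(x,t)>0$. Put $\varrho=R(K^{m-1}\vartheta)^{\gamma/2}\le R$ and $F=kH(x,\varrho)\ge u^m(x,t)$. Both estimates follow if we show that $F^\theta\le C\varrho^2/\vartheta$.

This is clear unless $\tau(x,\varrho)k^{-\theta}=\varrho^2F^{-\theta}$ is less than a small multiple of $\vartheta$. In that case Theorem~\ref{teo:harnack} applies, and $\om\ge ck$ in $\Om(x,\varrho)$ at some time in $(t,T)$. We use~\eqref{eq:K} at that time, and then~\eqref{eq:wide}, to get
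\[
c\varrho^NH(x,\varrho)F^{1/m}\le KV(2R)\le CKR^{N+\frac2{m-1}}(R/\varrho)^dH(x,\varrho).
\]
By the choice of $\varrho$, this reads $F^{1/m}\le C(\varrho^2/\vartheta)^{1/(m-1)}$.
\end{proof}

As a consequence, the class of solutions defined by~\eqref{eq:K} is compact.

\begin{lema}
\label{lem:compact}
Every solution satisfying~\eqref{eq:K} has a trace. If the solutions $u_n$ satisfy~\eqref{eq:K} and their traces converge vaguely on $\overline\Om$ to $\lambda$, then along a subsequence $u_n^m/h\to u^m/h$ locally uniformly in $\overline\Om\times(0,T)$, where $u$ is a solution with trace $\lambda$ that satisfies~\eqref{eq:K}.
\end{lema}
\begin{proof}
Let $\psi\in C_c(\overline\Om)$. Since $V$ grows polynomially, \eqref{eq:K} shows that $\int u(t)h|A_s\psi-\psi|\to0$ as $s\to0$, uniformly in $t$ and $u$. For fixed $s$, \eqref{eq:identity} and~\eqref{eq:moment} show that $t\mapsto\int u(t)hA_s\psi$ is $\gamma$-H\"older continuous in $(0,T/2]$, uniformly in $u$. Hence the functions $t\mapsto\int u(t)h\psi$ have a common modulus of continuity in $(0,T/2]$. This gives the existence of the trace and its stability. The convergence follows from~\eqref{eq:smoothing} and Theorem~\ref{teo:BHP}, and the limit is a solution by the local energy estimate.
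\end{proof}

Next we propagate the norm $\|\cdot\|_r$, in the spirit of~\cite{BCP}. Let $0\le\psi_R\le1$ be continuous, equal to $1$ in $B_{LR}$ and supported in $B_{2LR}$, and let $\phi_R=A_{R^2}\psi_R$. If the constant $L$ is large, then
\[
\phi_R\ge\tfrac12\quad\text{in }\Om(0,R),\qquad\phi_R\le1,\qquad\phi_R+Q_{R^2}\psi_R\le Ce^{-c|x|^2/R^2}.
\]
For $0\le u_0\in C_c(\Om)$, problem~\eqref{eq:main} has a global solution with datum $u_0$. It is continuous in $\overline\Om\times[0,\infty)$, and its support is bounded on bounded time intervals~\cite{DiB1,Vazquez-book}.

\begin{lema}
\label{lem:apriori}
Let $0\le u_0\in C_c(\Om)$ and $\|hu_0\|_r\le K$. Then, for $t\le c_1K^{1-m}$ and $R\ge r$,
\[
\|hu(t)\|_r\le C_1K,\qquad\Big|\int_\Om(u(t)-u_0)h\phi_R\,dx\Big|\le CK(K^{m-1}t)^\gamma V(R).
\]
\end{lema}
\begin{proof}
Summing over dyadic annuli, and using that $V(2R)\le CV(R)$, we get $\int u_0h\phi_R\le C_0KV(R)$ for some $C_0\ge1$. Let $C_1=4C_0$ and $c_1\le C_1^{1-m}$. As long as the first estimate holds on $[0,t]$, the second follows in the same way from~\eqref{eq:identity} with $s=R^2$ and~\eqref{eq:moment} with $T=t$. In turn, it implies that
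\[
\|hu(t)\|_r\le2C_0K+2CKc_1^\gamma<C_1K
\]
if $c_1$ is small. Since $t\mapsto\|hu(t)\|_r$ is continuous, the lemma follows.
\end{proof}

We now show that every solution satisfies a bound like~\eqref{eq:K}. This is the counterpart of the estimate of Aronson and Caffarelli~\cite{AC}.

\begin{lema}
\label{lem:AC}
Let $u$ be any solution in $\Om\times(0,T)$, and let $0<t'<t''<T$. There is $r>0$, depending on $u$, $t'$ and $t''$, such that
\[
\|hu(s)\|_r\le C_2(t''-t')^{-1/(m-1)},\qquad0<s\le t'.
\]
\end{lema}
\begin{proof}
Call $K$ the right-hand side, and suppose that $\int_{\Om(0,R)}u(s)h>KV(R)$ for some $s\le t'$. We must bound $R$ independently of $s$. Choose $v_0\in C_c(\Om(0,R))$ with $0\le v_0\le u(s)$ and $\int v_0h=KV(R)$, so that $\|hv_0\|_R=K$. By comparison, the solution $v$ with datum $v_0$ satisfies $v(t)\le u(s+t)$.

Let $t_1=c_2K^{1-m}$, with $c_2$ small. Lemma~\ref{lem:apriori} gives $\int v(t_1)h\phi_R\ge KV(R)/4$ and $\|hv(t_1)\|_R\le C_1K$. By the decay of $\phi_R$, the set $\{|x|\ge L'R\}$ contributes at most half of this integral if the constant $L'$ is large. Therefore $v(x_1,t_1)\ge cKR^{2/(m-1)}$ at some $x_1\in\Om(0,L'R)$. Hence
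\[
\om(x_1,s+t_1)\ge k:=\frac{cK^mR^{2/\theta}}{H(0,R)},\qquad\text{and}\qquad\tau(0,R)k^{-\theta}=CK^{1-m}.
\]
By~\eqref{eq:tau}, there is a constant $\eta\in(0,1)$ such that $\tau(x_1,\eta R)k^{-\theta}\le t_1$. Theorem~\ref{teo:harnack} shows that $\om\ge ck$ in $\Om(x_1,\eta R)$ at some time not later than $s+CK^{1-m}$. Then Proposition~\ref{prop:expansion}, used in $\Om(0,(L'+1)R)$, gives
\[
\om(0,t'')\ge c\big(\tau(0,R)/t''\big)^{1/\theta}.
\]
All the waiting times are multiples of $K^{1-m}$, so they add up to less than $t''-t'$ if $C_2$ is large. The left-hand side is finite by Theorem~\ref{teo:BHP}, while $\tau(0,R)\to\infty$ as $R\to\infty$ by~\eqref{eq:tau}. This bounds $R$.
\end{proof}

We are ready for the classification. Uniqueness is proved by comparing potentials after a shift in time, an idea due to Pierre~\cite{Pierre}.

\begin{proof}[Proof of Theorem~\ref{teo:widder}]
(i) We may assume that $T<\infty$. Apply Lemma~\ref{lem:AC} with $t'=T/3$ and $t''=2T/3$, and then Lemma~\ref{lem:compact}. The bound on $\|hu(s)\|_r$ passes to the trace.

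\smallskip

(ii) Let $u_1$ and $u_2$ have trace $\lambda$, and fix $t'<T$. In this part constants may depend on the solutions and on $t'$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. By Lemmas~\ref{lem:AC} and~\ref{lem:smoothing},
\begin{equation}
\label{eq:coef}
u_i^{m-1}(x,t)\le C\langle x\rangle^2t^{\gamma-1},\qquad0<t\le t'.
\end{equation}
By~\eqref{eq:moment}, the functions $W_i(t)=\int_0^tu_i^m\,ds$ are finite almost everywhere, and $\int_{\Om(0,R)}W_i(t)h$ grows polynomially in $R$. Let $0<a,b\le t'$. We let $t_1\to0$ in~\eqref{eq:identity}, with $s=1$, for both solutions, and subtract. The terms $\int A_1\psi\,d\lambda$ cancel. Since $\psi$ is arbitrary, $Z_{a,b}=W_1(a)-W_2(b)$ satisfies
\[
Z_{a,b}=P_1Z_{a,b}-\int_0^1P_\xi\big(u_1(a)-u_2(b)\big)\,d\xi\quad\text{a.e.}
\]
By~\eqref{eq:gauss} and~\eqref{eq:coef}, the right-hand side is continuous in $\overline\Om$, vanishes on $\partial\Om$, and is bounded by $C_{a,b}\langle x\rangle^p$ for a fixed $p\ge2/\theta$. We work with this representative. It satisfies
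\[
\Delta Z_{a,b}=u_1(a)-u_2(b),\qquad\partial_aZ_{a,b}=u_1^m(a),\qquad\partial_bZ_{a,b}=-u_2^m(b).
\]
It is of class $C^2$ in $x\in\Om$, because the $u_i$ are locally H\"older continuous.

Fix $a\in(0,t')$. As $b$ decreases to $0$, $Z_{a,b}$ increases, and its limit equals $W_1(a)\ge0$ almost everywhere. The limit is in fact nonnegative at every $x\in\Om$. Indeed, $\Delta Z_{a,b}\le u_1(a)$, so $Z_{a,b}(x)$ is at least its average over $B(x,\varrho)$ minus $C_{a,x}\varrho^2$, and we let $b\to0$ and then $\varrho\to0$. Given $\eta>0$, the sets $\{Z_{a,b}\le-\eta\langle x\rangle^{p+1}\}$ are therefore compact and nested, with empty intersection. So one of them is empty, and we fix such a $b<a$.

For $0\le t\le t'-a$, the function $z(\cdot,t)=Z_{a+t,b+t}$ satisfies $z_t=e(x,t)\Delta z$, where $0\le e\le C\langle x\rangle^2t^{\gamma-1}$ by~\eqref{eq:coef}. Put $Y=\eta\exp(C't^\gamma)\langle x\rangle^{p+1}$. If $C'$ is large, independently of $a$, $b$ and $\eta$, then $Y_t>e\Delta Y$ for $t>0$. Moreover, $z+Y$ is positive at $t=0$, on $\partial\Om$, and for large $|x|$. It cannot have a first zero, so it is positive everywhere. Thus
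\[
W_1(a+t)\ge W_2(b+t)-Y\ge W_2(t)-Y\quad\text{a.e.}
\]
Letting $\eta\to0$ and then $a\to0$, we get $W_1(t)\ge W_2(t)$ for $t<t'$. By symmetry equality holds, and hence $u_1=u_2$.

\smallskip

(iii) We may assume that $\lambda\ne0$. Let $r>0$ and $K=\|\lambda\|_r<\infty$. Restrict $\lambda$ to $B_n$ and spread its mass into $\Om$, moving it by less than $r/n$. This gives data $0\le u_{0,n}\in C_c(\Om)$ with $hu_{0,n}\to\lambda$ vaguely and $\|hu_{0,n}\|_r\le CK$. Lemmas~\ref{lem:apriori} and~\ref{lem:compact} yield a solution with trace $\lambda$ such that
\begin{equation}
\label{eq:existence}
\|hu(t)\|_r\le C\|\lambda\|_r,\qquad0<t<c\|\lambda\|_r^{1-m}.
\end{equation}
By (ii), the solutions obtained for different values of $r$ extend one another, and we let $r\to\infty$.
\end{proof}

We finally return to the large time behavior in cones.

\begin{proof}[Proof of Corollary~\ref{cor:near}]
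The solution $u_k(x,t)=k^\alpha u(k^\beta x,kt)$ has as trace the image $\lambda_k$ of the trace of $u$ under $x\mapsto k^{-\beta}x$. Thus $\lambda_k\to M\delta_0$ as $k\to\infty$, and $\|\lambda_k\|_r\le M/V(r)$. If $r$ is large, uniqueness and~\eqref{eq:existence} show that all the $u_k$ satisfy~\eqref{eq:K} with $T=2$ and a common $K$. By Lemma~\ref{lem:compact} and uniqueness,
\[
k^{m\alpha+d_0\beta}\om(k^\beta x,k)=\frac{u_k^m(x,1)}{h(x)}\longrightarrow\frac{D_M^m(x,1)}{h(x)}
\]
locally uniformly in $\overline\Om$. Uniqueness also shows that $D_M$ is invariant under this scaling, which proves the first assertion.

In the near field the limit is the value of $D_M^m/h$ at $(0,1)$. By Theorem~\ref{teo:harnack}, this quotient is positive at $(0,t)$ for large $t$, and hence at $(0,1)$ by self-similarity. Its dependence on $M$ follows from $D_M(x,t)=MD_1(x,M^{m-1}t)$.
\end{proof}

\end{document}
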